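# The nonlocal-to-local limit for scalar conservation laws in several space dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of inviscid nonlocal conservation laws on $\mathbb R^d$ converge strongly to the Kruzhkov entropy solution as the interaction range $\varepsilon$ tends to zero. The result holds for all times and all data with values in $[0,1]$. For velocity-averaged models, the kernel needs only the sign condition equivalent to the maximum principle, a second moment, and Cramér's non-lattice condition. For BV data and nondegenerate coefficients the error is $O(\sqrt\varepsilon)$, and this rate is optimal. The proof extends the relaxation identity and the rearrangement argument of Bressan and Shen. It uses no total variation bound on the nonlocal solution.

## 1. The problem and previous results

Amorim, Colombo and Teixeira [1] asked whether solutions of a conservation law with nonlocal velocity converge to the entropy solution of the local law when the kernel concentrates. Colombo, Crippa and Spinolo [10] showed that this fails in general, and proved convergence in the presence of a fixed viscosity.

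In **one dimension**, much is now known for one-sided monotone kernels.

* Bressan and Shen [5, 6] treated the exponential kernel by writing the equation as a relaxation system. In [5] they obtained entropy admissibility from the Hardy–Littlewood inequality. Their positivity assumption on the data was removed in [7].
* Colombo, Crippa, Marconi and Spinolo [9] treated convex kernels, with rate $\sqrt\varepsilon$ for the averaged density. De Nitti and Huang [12] obtained convergence of the density itself by a Fourier argument.
* Friedrich, Göttlich, Keimer and Pflug [13] treated averaged velocities, for exponential kernels or monotone data.
* Coclite, De Nitti and Huang [8] treated non-convex kernels and $L^1\cap L^\infty$ data by compensated compactness.
* Keimer and Pflug [14] proved weak-$*$ convergence for all monotone kernels and general fluxes through the Hamilton–Jacobi equation, with a quantitative estimate for convex fluxes.

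All these arguments are one-dimensional. For $d\ge2$, Ben Porat [3] recently treated certain *linear* transport equations. He notes that without viscosity the limit in dimension higher than one "is largely open". I know of no previous convergence theorem past shock formation for an inviscid, nonlinear, nonlocal continuity equation in $d\geq2$.

This paper proves such a theorem, with the optimal rate. It applies to a standard crowd model, and it extends the approximation principle of [14] to all dimensions, with strong convergence.

## 2. Results

### The models

Let $0<\varepsilon\le1$ and $0\le\nu\le1$. The main case is $\nu=0$. Consider

$$
\partial_tu+\operatorname{div}\sum_{j=1}^N g_j(u)\,U_j=\nu\Delta u,\qquad u(0)=u_0\in L^\infty(\mathbb R^d;[0,1]).\tag{1}
$$

Each term has a mobility $g=g_j\in C^1([0,1])$, positive on $(0,1)$, and a nonincreasing speed law $v=v_j\in C^1([0,1])$. Write $\tau_zu(x)=u(x+\varepsilon z)$. Each velocity $U=U_j$ is of one of two types.

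**Type A (averaged velocity).**
$$U=\int v(\tau_zu)\,K(dz),\qquad a:=K(\mathbb R^d),$$
where $K$ is an admissible kernel, as defined below. For affine $v$ this is the same as averaging the density.

**Type B (exponentially averaged density).**
$$U=a\,v(q),\qquad q=\int_0^\infty e^{-s}\,\tau_{sa}u\,ds,$$
where $a\in\mathbb R^d\setminus\{0\}$, $v\in C^2$, and $v'<0$ on $[0,1]$. This is the velocity of [5] in the direction $a$.

**Definition.** A *kernel* is a nonzero $\mathbb R^d$-valued measure $K$ on $\mathbb R^d$ with $\int(1+|z|^2)|K|(dz)<\infty$. Let $E$ be the linear span of its support. The kernel is *admissible* if:

**(K1)** There is a finite measure $\mu\ge0$ on $\mathbb R^d\setminus\{0\}$ such that
$$\int\nabla\varphi\cdot dK=\int(\varphi(z)-\varphi(0))\,\mu(dz)\qquad\text{for all }\varphi\in C^1_c(\mathbb R^d).$$

**(K2)** The function $\psi(\xi)=\int(1-\cos\xi\cdot z)\,\mu(dz)$ satisfies $\liminf_{\xi\in E,\ |\xi|\to\infty}\psi(\xi)>0$.

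By a cutoff argument, (K1) extends to bounded $C^1$ functions with bounded gradient. Condition (K2) is a form of Cramér's condition. It holds, for example, if $\mu$ has a nonzero absolutely continuous part on $E$.

The formal limit of (1) is
$$
\partial_t\bar u+\operatorname{div}f(\bar u)=0,\qquad \bar u(0)=u_0,\qquad f=\sum_j a_jg_jv_j.\tag{2}
$$
Throughout, $\bar u$ denotes its Kruzhkov solution.

### Solutions

For $k\in[0,1]$ let $\sigma_k^+(s)=\mathbf 1_{s>k}$ and $\sigma_k^-(s)=-\mathbf 1_{s<k}$. When $\sigma$ is one of these or their sum, put
$$\eta_\sigma(s)=\sigma(s)(s-k),\qquad h_\sigma(s)=\sigma(s)\big(h(s)-h(k)\big)\quad\text{for any function }h.$$

An *entropy solution* of (1) is a distributional solution on $[0,\infty)\times\mathbb R^d$, with values in $[0,1]$ and weak-$*$ continuous in time, such that
$$
\partial_t\eta_\sigma(u)+\sum_j\Big[\operatorname{div}\big(g_{j,\sigma}(u)U_j\big)+g_j(k)\,\sigma(u)\operatorname{div}U_j\Big]\le\nu\Delta\eta_\sigma(u)\tag{3}
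$$
for all $k$ and $\sigma=\sigma_k^\pm$. Such inequalities always include the initial datum, here $\eta_\sigma(u_0)$, in their weak formulation. By (5) below, $\operatorname{div}U_j$ is bounded, so (3) makes sense.

Set
$$\chi(x)=e^{-\sqrt{1+|x|^2}},\qquad \|F\|_\chi=\int|F|\chi\,dx,\qquad TV_\chi(F)=\int\chi\,d|DF|.$$

**Theorem 1 (local limit).** Let $d\ge1$ and $T>0$, and let $u^{\varepsilon,\nu}$ be any entropy solutions of (1).

(a) For every $u_0$, we have $\sup_{t\le T}\|u^{\varepsilon,\nu}(t)-\bar u(t)\|_\chi\to0$ as $\varepsilon+\nu\to0$.

(b) Suppose that for some $c>0$ and all $j$,
$$g_j(s)\ge c\,s(1-s),\qquad v_j'(s)\le-c\qquad\text{on }[0,1].\tag{H}$$
Then, with $C$ independent of $\varepsilon$, $\nu$ and $u_0$,
$$\sup_{t\le T}\|u^{\varepsilon,\nu}(t)-\bar u(t)\|_\chi\le C\,\big(1+TV_\chi(u_0)\big)\sqrt{\varepsilon+\nu}.$$

Vacuum is allowed. No convexity or genuine nonlinearity of $f$ is assumed, and no relation between $\varepsilon$ and $\nu$ is needed.

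**Theorem 2 (existence).**

(a) If $\nu>0$, an entropy solution exists.

(b) Let $\nu=0$. Suppose every term is of type A, with $g_j(s)=s$, $K_j\in L^1$, and
$$\|K_j(\cdot+h)-K_j\|_{L^1}\le C|h|\log(1/|h|)\qquad\text{for }|h|\le\tfrac12.\tag{K3}$$
Then a global distributional solution with values in $[0,1]$ exists, and every such solution is an entropy solution.

**Proposition 3 (kernels).**

(a) Let $K$ be a kernel whose divergence is a finite measure. Let $v'<0$ and $U=\int v(\tau_zu)K(dz)$. Then (K1) is equivalent to the following maximum principle: for every $u\in C^1(\mathbb R^d;(0,1))$ with bounded gradient, $\operatorname{div}(uU)\ge0$ at each global maximum point of $u$.

(b) Let $d\ge2$. Let $\kappa\ge0$ belong to $BV(S^{d-1})$, and let $w\ge0$ be bounded and nonincreasing with $\int_0^\infty r^2w\,dr<\infty$. Then every nonzero kernel
$$K(z)=\frac{z}{|z|^d}\,\kappa\Big(\frac z{|z|}\Big)\,w(|z|)$$
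satisfies (K1), (K2) and (K3).

**Corollary 4.**

(a) *Every flux.* Let $d\ge2$ and $f\in C^2([0,1];\mathbb R^d)$. There is an inviscid nonlocal continuity equation $\partial_tu+\operatorname{div}\big(u\sum_{j=1}^{2d}U_j\big)=0$, with compactly supported $L^1$ kernels, that has global $[0,1]$-valued solutions for every $u_0$. All of them converge to the Kruzhkov solution with flux $f$, at rate $\sqrt\varepsilon$ for BV data.

(b) *A crowd model.* Let $0<\alpha_0<\pi$ and $\Omega=\{z\in\mathbb R^2:|z|<1,\ |\arg z|<\alpha_0\}$. The same conclusions hold for
$$
\partial_tu+\operatorname{div}\Big(u\Big[2\sin\alpha_0\,e_1-\frac1\varepsilon\int_{x+\varepsilon\Omega}\frac{y-x}{|y-x|^2}\,u(t,y)\,dy\Big]\Big)=0,\tag{4}
$$
with limit equation $\partial_t\bar u+2\sin\alpha_0\,\partial_{x_1}\big(\bar u(1-\bar u)\big)=0$.

(c) *Optimality.* For $u_0=\mathbf 1_{x_2>0}$, equation (4) has entropy solutions $u^\varepsilon$ with
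$$\liminf_{\varepsilon\to0}\ \varepsilon^{-1/2}\sup_{t\le T}\|u^\varepsilon(t)-\bar u(t)\|_\chi>0.$$

Equation (4) is a crowd model of Cristiani–Piccoli–Tosin type [11]: a constant desired velocity plus inverse-distance repulsion in a cone of vision.

**Scope.** Condition (K2) excludes lattice measures $\mu$, such as the one arising from the constant kernel in $d=1$. Nonlinear functions of an averaged density are covered only for exponential kernels. Outside the setting of Theorem 2(b), I do not prove existence at $\nu=0$. There, Theorem 1 applies to the viscous solutions and to any inviscid entropy solution. Uniqueness at $\nu=0$ is neither claimed nor needed.

**Method.** Section 3 turns the rearrangement argument of [5] into an exact identity on each level set. Section 4 uses the resulting dissipation to bound squared increments at scale $\varepsilon$. Section 5 shows that the error in the entropy flux is $\varepsilon$ times a divergence, up to terms controlled by the dissipation. We then use Kuznetsov's method [16] in the form that needs regularity only of the limit, as in Bouchut–Perthame [4]. In one dimension, related dissipation estimates appear in [8].

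In Sections 3–5, $u$ is an entropy solution, and constants depend only on $d$, $T$ and the model. We drop the index $j$ when treating a single term.

## 3. Relaxation and rearrangement

For a continuous, piecewise $C^1$ function $h$ on $[0,1]$, define
$$A[h]=\int h(\tau_zu)\,K(dz)\quad\text{(type A)},\qquad A[h]=a\,h(q)\quad\text{(type B)}.$$
Then $U=A[v]$ and $|A[h]|\le C\|h\|_\infty$. The following *relaxation identity* holds in distributions:
$$
\varepsilon\operatorname{div}A[h]=
\begin{cases}\displaystyle\int\big(h(\tau_zu)-h(u)\big)\,\mu(dz)&\text{(A)},\\[2mm] h'(q)\,(q-u)&\text{(B)}.\end{cases}\tag{5}
$$

For type A, apply (K1) to $\varphi(z)=F(x+\varepsilon z)$, where $F$ is a mollification of $h(u)$, and pass to the limit. For type B, use $\varepsilon a\cdot\nabla q=q-u$ and the chain rule along lines. On any level set of $q$ we have $q=u$ a.e., so the value assigned to $h'$ at a corner is irrelevant.

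**Lemma 5.** For $\sigma=\sigma_k^+$, $\sigma_k^-$ or their sum,
$$\sigma(u)\operatorname{div}U=\operatorname{div}A[v_\sigma]+\varepsilon^{-1}D_\sigma,$$
where
$$
D_\sigma=\begin{cases}\displaystyle\int|\sigma(u)-\sigma(\tau_zu)|\,|v(\tau_zu)-v(k)|\,\mu(dz)&\text{(A)},\\[2mm] |\sigma(u)-\sigma(q)|\,|v'(q)|\,|u-q|&\text{(B)}.\end{cases}
$$

*Proof.* For $\alpha,\beta\in[0,1]$,
$$
\sigma(\alpha)\big(v(\beta)-v(\alpha)\big)-\big(v_\sigma(\beta)-v_\sigma(\alpha)\big)=\big(\sigma(\alpha)-\sigma(\beta)\big)\big(v(\beta)-v(k)\big).\tag{6}
$$
If $\sigma(\alpha)>\sigma(\beta)$ then $\beta\le k$, and if $\sigma(\alpha)<\sigma(\beta)$ then $\beta\ge k$. So the right side is nonnegative. Together with (5), this proves case A.

In case B, (5) gives
$$\varepsilon\big(\sigma(u)\operatorname{div}U-\operatorname{div}A[v_\sigma]\big)=(\sigma(u)-\sigma(q))\,v'(q)\,(q-u),$$
which is nonnegative because $\sigma$ is nondecreasing. ∎

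Identity (6) is a pointwise form of the Hardy–Littlewood inequality, with its deficit. For $v(s)=1-s$, integrating it in $x$ and against $2k\,dk$ gives $\int u^2\tau_zu\le\int u^3$, the inequality behind the entropy argument of [5].

Inserting Lemma 5 into (3), we obtain
$$
\partial_t\eta_\sigma(u)+\sum_j\operatorname{div}F_{j,\sigma}+\frac1\varepsilon\sum_jg_j(k)D_{j,\sigma}\le\nu\Delta\eta_\sigma(u),\qquad F_\sigma:=g_\sigma(u)\,U+g(k)\,A[v_\sigma].\tag{7}
$$
By addition, (7) also holds for $\sigma=\operatorname{sgn}(\cdot-k)$.

## 4. Increments at scale $\varepsilon$

Define
$$\|F\|_*=\sup_{x_0}\int_0^T\!\!\int_{B_1(x_0)}|F|\,dx\,dt,\qquad e(\alpha,\beta)=|\alpha-\beta|\,|v(\alpha)-v(\beta)|,$$
and
$$r=\int e(u,\tau_zu)\,|K|(dz)\quad\text{(A)},\qquad r=e(u,q)\quad\text{(B)}.$$

In type A the dissipation involves shifts distributed according to $\mu$, while $r$ involves shifts distributed according to $|K|$. The next lemma passes from one to the other. It is the only place where (K2) is used.

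**Lemma 6.** Let $K$ be admissible. Suppose $|W|\le C_0$ and $\big\|\int|\tau_zW-W|^2\mu(dz)\big\|_*\le C_0\varepsilon$. Then, with $C$ depending also on $C_0$,
$$\big\||\tau_zW-W|^2\big\|_*\le C(1+|z|^2)\,\varepsilon\qquad\text{for every }z\in E.$$

*Proof.* Choose $R\geq1$ and $c>0$ such that $\psi(\xi)\ge c$ for $\xi\in E$ with $|\xi|\ge R$. For integers $n$ we have $\psi(n\xi)\le n^2\psi(\xi)$. Taking $n=\lceil R/|\xi|\rceil$ gives
$$\psi(\xi)\ge c'\min(1,|\xi|^2)\qquad\text{on }E.$$
The measure $\mu$ is concentrated on $E$, so $\psi(\xi)$ depends only on the projection of $\xi$ onto $E$. Hence
$$1-\cos\xi\cdot z\le C(1+|z|^2)\,\psi(\xi)\qquad(z\in E,\ \xi\in\mathbb R^d).$$
By Plancherel's theorem, for $G\in L^2(\mathbb R^d)$ and $z\in E$,
$$
\|\tau_zG-G\|_2^2\le C(1+|z|^2)\int\|\tau_{z'}G-G\|_2^2\,\mu(dz').\tag{8}
$$

Let $\zeta$ be a translate of a fixed smooth cutoff, equal to $1$ on $B_1(x_0)$ and supported in $B_2(x_0)$. Then
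$$
\tau_z(\zeta W)-\zeta W=\zeta\,(\tau_zW-W)+(\tau_z\zeta-\zeta)\,\tau_zW.\tag{9}
$$
The last term has squared $L^2$ norm at most $C\min(1,\varepsilon^2|z|^2)$. Applying (K1) to $\varphi(z)=\varepsilon^2|z|^2/(1+\varepsilon^2|z|^2)$, whose gradient is bounded by $\varepsilon$, gives
$$\int\min(1,\varepsilon^2|z|^2)\,\mu(dz)\le C\varepsilon.$$
So for $G=\zeta W(t)$, the time integral of the right side of (8) is at most $C(1+|z|^2)\varepsilon$. Using (9) once more on the left side finishes the proof. ∎

**Lemma 7.** For each $\theta>0$ we have $\|r\|_*\le C\theta+C_\theta\varepsilon$. Under (H), $\|r\|_*\le C\varepsilon$.

*Proof.* For $0<k<1$, let $\sigma_k=\sigma_k^-$ if $k\le\frac12$, and $\sigma_k=\sigma_k^+$ otherwise. On $[0,1]$, the functions $\eta_{\sigma_k}$, $g_{j,\sigma_k}$ and $v_{j,\sigma_k}$ are bounded by $Ck(1-k)$. Hence so are all the fluxes $F_{j,\sigma_k}$.

Test (7) with a cutoff equal to $1$ on $[0,T]\times B_1(x_0)$. All the dissipation terms are nonnegative, so each satisfies $g(k)\|D_{\sigma_k}\|_*\le C\varepsilon\,k(1-k)$. Put
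$$p(k)=\min\Big\{1,\frac{g(k)}{k(1-k)}\Big\}>0,\qquad\Psi(s)=\int_0^sp\,|v'|,\qquad L=1+\|v'\|_\infty.$$
Integrating in $k$ gives
$$
\Big\|\int_0^1p(k)\,D_{\sigma_k}\,dk\Big\|_*\le C\varepsilon.\tag{10}
$$

*Type A.* Let $I$ be the interval between $\alpha$ and $\beta$. Since $p\ge\Psi'/L$ and $|v(\beta)-v(k)|\ge|\Psi(\beta)-\Psi(k)|$,
$$\int_Ip(k)\,|v(\beta)-v(k)|\,dk\ge\frac1L\int_I\Psi'(k)\,|\Psi(\beta)-\Psi(k)|\,dk=\frac{|\Psi(\beta)-\Psi(\alpha)|^2}{2L}.$$
By (10), Lemma 6 applies to $W=\Psi(u)$. Since $|K|$ has a second moment,
$$\Big\|\int|\Psi(\tau_zu)-\Psi(u)|^2\,|K|(dz)\Big\|_*\le C\varepsilon.$$

*Type B.* The function inside the norm in (10) equals $|v'(q)|\,|u-q|\,\big|\int_q^up\big|$. Also $|v'|$ is bounded below, and
$$|\Psi(u)-\Psi(q)|\le L\Big|\int_q^up\Big|\le L|u-q|.$$
Hence $\big\||\Psi(u)-\Psi(q)|^2\big\|_*\le C\varepsilon$.

*Conclusion.* Since $p>0$, the equality $\Psi(\alpha)=\Psi(\beta)$ implies $e(\alpha,\beta)=0$. By compactness of $[0,1]^2$,
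$$e(\alpha,\beta)\le\theta+C_\theta|\Psi(\alpha)-\Psi(\beta)|^2.$$
Under (H), $\Psi'$ is bounded below, and this holds with $\theta=0$. Both claims follow. ∎

## 5. Proof of Theorem 1

### The entropy flux

Now let $\sigma=\operatorname{sgn}(\cdot-k)$, and let
$$Q(s,k)=\operatorname{sgn}(s-k)\big(f(s)-f(k)\big)=\sum_ja_j\,(g_jv_j)_\sigma(s)$$
be the Kruzhkov flux.

**Lemma 8.** For each term and each $k\in[0,1]$,
$$F_\sigma=a\,(gv)_\sigma(u)+\varepsilon\operatorname{div}S_k+R_k,$$
where the matrix field $S_k$ and the vector field $R_k$ satisfy
$$|S_k|\le C,\qquad|S_k-S_{k'}|\le C|k-k'|,\qquad|R_k|\le Cr+|a|\,g(k)D_\sigma.$$

*Proof.* Let
$$H_k(s)=-\Big|\int_k^sgv'\Big|,\qquad\text{so that}\qquad H_k'=\sigma gv'=\big(g_\sigma+g(k)\sigma\big)v'.$$
The function $H_k(s)$ is bounded and Lipschitz in $k$, uniformly in $s$. For all $\alpha,\beta$,
$$
g_\sigma(\alpha)\big(v(\beta)-v(\alpha)\big)+g(k)\big(v_\sigma(\beta)-v_\sigma(\alpha)\big)=H_k(\beta)-H_k(\alpha)+\int_\alpha^\beta\big(g_\sigma(\alpha)-g_\sigma(s)\big)v'(s)\,ds.
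$$
The last integral is at most $\|g'\|_\infty\,e(\alpha,\beta)$ in absolute value. Take $\alpha=u$, and $\beta=\tau_zu$ or $\beta=q$. Since $g_\sigma v+g(k)v_\sigma=(gv)_\sigma$, we get
$$
\big|F_\sigma-a\,(gv)_\sigma(u)-\big(A[H_k]-aH_k(u)\big)\big|\le Cr.\tag{11}
$$

*Type A.* Here $A[H_k]-aH_k(u)=\varepsilon\operatorname{div}S_k$ exactly, where the divergence acts on the second index and
$$(S_k)_{il}=\int z_l\int_0^1H_k(\tau_{sz}u)\,ds\;K_i(dz).$$

*Type B.* Take $S_k=H_k(q)\,a\otimes a$. Then $\varepsilon\operatorname{div}S_k=aH_k'(q)(q-u)$, so
$$A[H_k]-aH_k(u)-\varepsilon\operatorname{div}S_k=a\int_u^q\big(H_k'(s)-H_k'(q)\big)\,ds.$$
The functions $g_\sigma$ and $v'$ are Lipschitz, and $\sigma$ is monotone. Thus, for $s$ between $u$ and $q$,
$$|H_k'(s)-H_k'(q)|\le C|u-q|+g(k)\,|\sigma(u)-\sigma(q)|\,|v'(q)|.$$
The integral is therefore bounded by $C|u-q|^2+g(k)D_\sigma$, and $|u-q|^2\le Cr$.

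In both cases the lemma now follows from (11). ∎

From now on write $r=\sum_jr_j$, and set
$$\lambda=\varepsilon+\nu+\|r\|_*,\qquad\Sigma(t,x,k)=\nu|u-k|\,\mathrm{Id}-\varepsilon\sum_jS_{j,k}.$$
Both $|\Sigma|$ and its Lipschitz constant in $k$ are at most $C\lambda$.

Let $\phi\ge0$ be smooth, vanish for large $t$, and decay exponentially in $x$ together with its derivatives. It is a valid test function in (7), since all coefficients are bounded. Suppose also that
$$\varepsilon\,\max_j|a_j|\;|\nabla\phi|\le\phi.\tag{12}$$
Then the dissipation in (7) absorbs the term $|a|g(k)D_\sigma$ in the bound for $R_k$. We obtain
$$
\iint\Big(|u-k|\,\partial_t\phi+Q(u,k)\cdot\nabla\phi+\Sigma(t,x,k):\nabla^2\phi+Cr|\nabla\phi|\Big)dx\,dt+\int|u_0-k|\,\phi(0,x)\,dx\ge0.\tag{13}
$$

### Doubling of variables

We use Kruzhkov's theorem [15] in the following form. For data with values in $[0,1]$, the equation in (2) has a unique entropy solution. It takes values in $[0,1]$ and lies in $C([0,\infty);L^1_{\rm loc})$. Any two entropy solutions, including constants, satisfy
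$$\partial_t|\rho-\tilde\rho|+\operatorname{div}Q(\rho,\tilde\rho)\le0.$$
Since $|\nabla\chi|\le\chi$, it follows that for $t\le T+1$,
$$
\|\rho(t)-\tilde\rho(t)\|_\chi\le C\|\rho_0-\tilde\rho_0\|_\chi,\qquad TV_\chi(\rho(t))\le C\,TV_\chi(\rho_0).\tag{14}
$$
The second bound is the first applied to translates.

**Proposition 9.** Let $\rho$ be the Kruzhkov solution with flux $f$ and datum $\rho_0\in L^\infty(\mathbb R^d;[0,1])$. Put $V=1+TV_\chi(\rho_0)$. Then
$$\sup_{t\le T}\|u(t)-\rho(t)\|_\chi\le C\|u_0-\rho_0\|_\chi+CV\sqrt\lambda.$$

*Proof.* Let $\delta=\sqrt\lambda$. The left side is at most $\int\chi$, so we may assume that $V<\infty$ and that $\lambda$ is small. In particular, we may assume $\varepsilon\max_j|a_j|\le\delta\le\frac12$.

Let $\omega_\delta(x)=c_d\,\delta^{-d}\chi(x/\delta)$, normalized to have integral $1$. Using $\chi(x+h)\le e^{|h|}\chi(x)$, we have
$$
|\nabla\omega_\delta|\le\frac{\omega_\delta}\delta,\qquad C^{-1}\chi\le\chi*\omega_\delta\le C\chi,\qquad\int|h|\,e^{|h|}\,\omega_\delta(h)\,dh\le C\delta.\tag{15}
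$$
Define
$$M(t)=\iint|u(t,x)-\rho(t,y)|\,\chi(y)\,\omega_\delta(x-y)\,dx\,dy.$$
For any $F\in BV_{\rm loc}$ we have $\|F(\cdot+h)-F\|_\chi\le|h|e^{|h|}TV_\chi(F)$. With (14) and (15), this gives
$$
\|u(t)-\rho(t)\|_\chi\le CM(t)+CV\delta,\qquad M(0)\le C\|u_0-\rho_0\|_\chi+CV\delta.\tag{16}
$$

Let $0\le\vartheta\in C_c^\infty([0,T))$, and let $\gamma_h$ be a mollifier supported in $(0,h)$, with $h<1$. Set
$$\phi=\vartheta(t)\,\gamma_h(t'-t)\,\chi(y)\,\omega_\delta(x-y).$$
As a function of $(t,x)$, this satisfies (12).

Apply (13) with $k=\rho(t',y)$ and integrate in $(t',y)$. Add the entropy inequality for $\rho$ with $k=u(t,x)$, integrated in $(t,x)$. The latter has no initial term, because $\phi$ vanishes at $t'=0$. The terms in the sum are handled as follows.

* The time derivatives add up to $\vartheta'\gamma_h\chi\omega_\delta$.

* The gradients add up to $\vartheta\gamma_h\omega_\delta\nabla\chi$, and $|Q(u,\rho)\cdot\nabla\chi|\le C|u-\rho|\chi$.

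* By (15), the spatial integral of the term containing $r$ is at most $C\delta^{-1}\vartheta\gamma_h\|r(t)\|_\chi$.

* Fix $t,t',x$. The function $y\mapsto\chi(y)\,\Sigma(t,x,\rho(t',y))$ is BV, and its variation measure is at most $C\lambda\chi\,(|D\rho(t')|+dy)$. One integration by parts in $y$, followed by integration in $x$, gives
$$\Big|\iint\chi(y)\,\Sigma(t,x,\rho(t',y)):\nabla^2\omega_\delta(x-y)\,dy\,dx\Big|\le C\lambda V\,\|\nabla\omega_\delta\|_{L^1}\le\frac{C\lambda V}\delta.$$

Let $h\to0$, using the time continuity of $\rho$. We find
$$\int\vartheta'M\,dt+\vartheta(0)M(0)+C\int\vartheta\,\Big(M+\frac{\lambda V+\|r(t)\|_\chi}\delta\Big)dt\ge0.$$
Covering $\mathbb R^d$ by unit balls shows that $\int_0^T\|r(t)\|_\chi\,dt\le C\|r\|_*\le C\lambda$. Gronwall's lemma now gives
$$M(t)\le CM(0)+CV\lambda/\delta\qquad\text{for a.e. }t\le T.$$
With (16), this proves the claim for a.e. $t$. Weak-$*$ continuity of $u$ and lower semicontinuity of the norm extend it to every $t\le T$. ∎

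**Proof of Theorem 1.** Under (H), Lemma 7 gives $\lambda\le C(\varepsilon+\nu)$. Proposition 9 with $\rho_0=u_0$ proves (b).

In general, Lemma 7 gives $\lambda\to0$ as $\varepsilon+\nu\to0$. By Proposition 9 and (14),
$$\limsup_{\varepsilon+\nu\to0}\ \sup_{t\le T}\|u^{\varepsilon,\nu}(t)-\bar u(t)\|_\chi\le C\|u_0-\rho_0\|_\chi$$
for every $\rho_0\in C_c^\infty(\mathbb R^d;[0,1])$. The right side can be made arbitrarily small, which proves (a). ∎

## 6. Proof of Theorem 2

In this section $\varepsilon$ is fixed, and constants may depend on it.

### Positive viscosity

Extend each $g_j$ continuously by constants outside $[0,1]$. Compute $U_j$ from the truncation $\hat u=\min(1,\max(0,u))$. The flux $\mathcal F[u]=\sum_jg_j(u)U_j$ is then a bounded Lipschitz map on $L^\infty$. The contraction principle gives a unique global solution of
$$u(t)=e^{\nu t\Delta}u_0-\int_0^t\operatorname{div}e^{\nu(t-s)\Delta}\mathcal F[u(s)]\,ds,$$
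bounded on bounded time intervals. By the local energy estimate for the heat equation, $u\in C_tL^2_{\rm loc}\cap L^2_{t,\rm loc}H^1_{\rm loc}$.

Since $U_j$ and $\operatorname{div}U_j$ are bounded, the chain rule applies. For smooth convex $\eta$, with $G_j(s)=\int_k^s\eta'g_j'$,
$$
\partial_t\eta(u)+\sum_j\Big[\operatorname{div}\big(G_j(u)U_j\big)+(\eta'g_j-G_j)(u)\operatorname{div}U_j\Big]=\nu\Delta\eta(u)-\nu\eta''(u)|\nabla u|^2.\tag{17}
$$
Letting $\eta'\to\sigma_k^\pm$ boundedly and pointwise, with $\eta(k)=0$, gives (3).

Take $\sigma=\sigma_1^+$ in (3). Then $g_{j,\sigma}=0$. On $\{u>1\}$ we have $\hat u=1$, so $\operatorname{div}U_j\ge0$ there by (5). Thus $(u-1)^+$ is a bounded subsolution of the heat equation with zero initial datum, and it vanishes. The choice $\sigma=\sigma_0^-$ gives $u\ge0$ in the same way. This proves (a).

### A transport lemma

The next lemma is of a standard type (compare [2]). We include its proof.

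**Lemma 10.** Let $b$ and $\operatorname{div}b$ be bounded, and suppose $|b(t,x+h)-b(t,x)|\le C|h|\log(1/|h|)$ for $|h|\le\frac12$. Let $\rho$ be a bounded distributional solution of $\partial_t\rho+\operatorname{div}(\rho b)=0$ with datum $\rho_0$. Then for every $B\in C^1$,
$$\partial_tB(\rho)+\operatorname{div}(B(\rho)b)+\big(\rho B'(\rho)-B(\rho)\big)\operatorname{div}b=0,\tag{18}$$
with datum $B(\rho_0)$.

*Proof.* Let $b_h$ be a spatial mollification of $b$ at a small scale $h$. Then
$$|b-b_h|\le Ch\log(1/h),\qquad|\nabla b_h|\le C_1\log(1/h).$$

We first show that bounded solutions are unique. Let $\rho_0=0$. Solve $\partial_t\phi_h+b_h\cdot\nabla\phi_h=0$ backward from $\phi_h(t_1)=\phi\in C_c^\infty$. The supports of $\phi_h$ are uniformly bounded, and $|\nabla\phi_h|\le Ch^{-C_1t_1}$. If $C_1t_1<1$, then
$$\int\rho(t_1)\,\phi\,dx=\int_0^{t_1}\!\!\int\rho\,(b-b_h)\cdot\nabla\phi_h\,dx\,dt\longrightarrow0.$$
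Iterating in time gives uniqueness.

It remains to construct one solution satisfying (18). Let $X_h(s;t,x)$ be the flow of $b_h$, and set
$$\rho_h(t,x)=\rho_0\big(X_h(0;t,x)\big)\exp\Big(-\int_0^t\operatorname{div}b_h\big(s,X_h(s;t,x)\big)\,ds\Big).$$
This function satisfies (18) with $b_h$ in place of $b$. On bounded time intervals, the flows converge uniformly by Osgood's lemma, and their Jacobians are bounded above and below uniformly in $h$.

Consequently $F\circ X_h$ is Cauchy in $L^1_{\rm loc}$ for every $F\in L^1_{\rm loc}$, as one sees by approximating $F$ with continuous functions. Since also $\operatorname{div}b_h\to\operatorname{div}b$ boundedly in $L^1_{\rm loc}$, the functions $\rho_h$ converge boundedly in $L^1_{\rm loc}$. Their limit satisfies (18). ∎

### Zero viscosity

Write $b[u]=\sum_jU_j$. By (K3) and (5), this field satisfies the hypotheses of Lemma 10, uniformly over all $[0,1]$-valued $u$. Letting $B\to\eta_\sigma$ and $B'\to\sigma$ in (18) shows that every $[0,1]$-valued distributional solution satisfies (3), with equality.

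For existence we propagate compactness in the manner of Lions [17]. Let $u_n$ be the solutions from (a) with $\nu_n\to0$, and put $b_n=b[u_n]$. Along a subsequence, in the weak-$*$ sense,
$$u_n\rightharpoonup u,\qquad b_n\rightharpoonup b,\qquad(u_n-u)^2\rightharpoonup m,\qquad u_n^2\rightharpoonup u^2+m.$$
The field $b$ inherits the hypotheses of Lemma 10. By (17),
$$
\partial_tu_n^2+\operatorname{div}(u_n^2b_n)+u_n^2\operatorname{div}b_n=\nu_n\Delta u_n^2-2\nu_n|\nabla u_n|^2.\tag{19}
$$
In particular, $\nu_n|\nabla u_n|^2$ is bounded in $L^1_{\rm loc}$.

By (1) and (19), any fixed spatial mollification of $u_n$ or $u_n^2$ is bounded in $BV_{\rm loc}$ in $(t,x)$, and so converges strongly. The fields $b_n$ are equicontinuous in $x$. Hence the mollification error, tested against $\phi\,b_n$ for a test function $\phi$, is small uniformly in $n$. It follows that
$$u_nb_n\rightharpoonup ub,\qquad u_n^2b_n\rightharpoonup(u^2+m)\,b.$$

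Thus $\partial_tu+\operatorname{div}(ub)=0$, and (18) holds for $u$ with $B(s)=s^2$. Subtract this identity from the limit of (19). Along a further subsequence,
$$\partial_tm+\operatorname{div}(mb)\le-\operatorname*{w-lim}_n\,(u_n^2-u^2)\operatorname{div}b_n,$$
with zero initial datum.

Split $\operatorname{div}b_n=\operatorname{div}b[u]+\operatorname{div}(b_n-b[u])$. The first part contributes $-m\operatorname{div}b[u]\le Cm$. For the second, (5) and Young's inequality give
$$|u_n^2-u^2|\,\big|\operatorname{div}(b_n-b[u])\big|\le C(u_n-u)^2+C\sum_j\int\tau_z(u_n-u)^2\,\mu_j(dz).$$
Therefore
$$\partial_tm+\operatorname{div}(mb)\le Cm+C\sum_j\int\tau_zm\,\mu_j(dz).$$

Testing with translates of $\chi$ shows that $Y(t)=\sup_{x_0}\int m(t,x)\chi(x-x_0)\,dx$ satisfies $Y(t)\le C\int_0^tY$ for a.e. $t$. Hence $m=0$. So $u_n\to u$ in $L^2_{\rm loc}$ and $b=b[u]$, which proves (b). ∎

## 7. Kernels, applications and optimality

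**Proof of Proposition 3.** (a) At a maximum point of $u$ we have $\operatorname{div}(uU)=u\operatorname{div}U$. Under (K1), this is nonnegative by (5).

Conversely, let $\varphi\ge0$ be a small test function supported away from $0$. Define $u$ by $v(u(x))=v(\frac12)+\varphi(x/\varepsilon)$. Then $0$ is a global maximum point of $u$, and the maximum principle gives $\int\nabla\varphi\cdot dK\ge0$. So the restriction $\mu$ of $-\operatorname{div}K$ to $\mathbb R^d\setminus\{0\}$ is nonnegative. Since $K$ is finite, $\operatorname{div}K$ has total mass zero. Hence $-\operatorname{div}K=\mu-\mu(\mathbb R^d)\delta_0$, which is (K1).

(b) In polar coordinates,
$$\int\nabla\varphi\cdot K\,dz=\int_{S^{d-1}}\!\kappa(\theta)\int_0^\infty w(r)\,\partial_r[\varphi(r\theta)]\,dr\,d\theta=\int_{S^{d-1}}\!\kappa(\theta)\int_{(0,\infty)}\big(\varphi(r\theta)-\varphi(0)\big)\,(-dw)(r)\,d\theta.$$
This is (K1), with $\mu$ the image of $\kappa\,d\theta\otimes(-dw)$ under $(\theta,r)\mapsto r\theta$.

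For $d\ge2$, the Fourier transform of $\kappa\,d\theta$ vanishes at infinity. This follows from stationary phase for smooth $\kappa$, and then by approximation in $L^1(S^{d-1})$. By dominated convergence in $r$, we get $\psi(\xi)\to\mu(\mathbb R^d)>0$ as $|\xi|\to\infty$. This is (K2).

Finally, for $|h|\le\frac12$,
$$\int_{|z|<3|h|}|K|\,dz\le C|h|,\qquad|DK|\big(\{|z|>|h|\}\big)\le C\int_{|h|}^\infty\frac{w(r)}r\,dr+C\|w\|_\infty\le C\log\frac1{|h|}.$$
Splitting $\int|K(z+h)-K(z)|\,dz$ at $|z|=2|h|$ gives (K3). ∎

**Proof of Corollary 4.** (a) The function $P(s)=(f(s)-f(0))/s$ is $C^1$ on $[0,1]$. Fix $\Lambda>\|P'\|_\infty$. By Proposition 3(b), there are compactly supported kernels $K_i^\pm$ satisfying (K1)–(K3) with $\int K_i^\pm=\pm e_i$. Take
$$g_i^\pm(s)=s,\qquad v_i^+(s)=P_i(s)-\Lambda s,\qquad v_i^-(s)=-\Lambda s.$$
Then (H) holds, and the flux in (2) is $f-f(0)$. Apply Theorems 1 and 2(b).

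(b) Take $g(s)=s$, $v(s)=1-s$ and $K(z)=z|z|^{-2}\mathbf 1_\Omega(z)$. Then $\int K=2\sin\alpha_0\,e_1$, and the same theorems apply.

(c) Here $\bar u(t)=u_0$ and $TV_\chi(u_0)<\infty$. The viscous solutions of Section 6 are independent of $x_1$, by uniqueness. Hence so is their limit $u^\varepsilon=u(t,y)$, where $y=x_2$.

The second component $K_2$ of $K$ is odd in $z_2$. For $\phi\in C_c^\infty(\mathbb R)$,
$$
\begin{aligned}
\frac d{dt}\int u\,\phi\,dy&=-\iint u(y)\,u(y+\varepsilon z_2)\,\phi'(y)\,K_2(z)\,dz\,dy\\
&=\frac12\iint u(y)\,u(y+\varepsilon z_2)\,\big(\phi'(y+\varepsilon z_2)-\phi'(y)\big)\,K_2(z)\,dz\,dy.
\end{aligned}
$$
The second line follows by reflecting $z_2$, translating $y$, and averaging the two expressions.

Put $W_\varepsilon(t,Y)=u^\varepsilon(t,\sqrt\varepsilon\,Y)$. Choose $\phi(y)=\Phi(y/\sqrt\varepsilon)$, where $\Phi\in C_c^\infty(\mathbb R)$ and $\Phi'(0)\ne0$. Then
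$$
\int\big(W_\varepsilon(T)-W_\varepsilon(0)\big)\Phi\,dY=\frac12\int_0^T\!\!\iint W_\varepsilon(t,Y)\,W_\varepsilon(t,Y+\sqrt\varepsilon z_2)\,\frac{\Phi'(Y+\sqrt\varepsilon z_2)-\Phi'(Y)}{\sqrt\varepsilon}\,K_2(z)\,dz\,dY\,dt.
$$

Suppose the error were $o(\sqrt\varepsilon)$ along some sequence $\varepsilon\to0$. Then $W_\varepsilon(t)\to\mathbf 1_{Y>0}$ in $L^1_{\rm loc}$, uniformly for $t\le T$. The left side would tend to $0$, while the right side would tend to
$$-\frac T2\,\Phi'(0)\int_\Omega\frac{z_2^2}{|z|^2}\,dz\ne0.$$
This contradiction proves (c). ∎
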